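# Baroclinic instability of the background state of the atmosphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Egan, Methven, Bourne and Cullen use optimal transport to select a zonally symmetric background state of the atmosphere with least energy. One purpose of this state is to decide whether disturbances grow. We prove that they do, for the compressible Euler equations on a rotating planet. We consider any smooth, symmetrically stable zonal flow whose surface angular velocity has a critical point at which the potential vorticity is non-zero, the wind increases with height and the potential temperature decreases poleward. Every such state is exponentially unstable for the linearised equations. If the critical point is non-degenerate and the winds are subsonic, then no power of the initial size of a disturbance bounds its later energy. An open and dense set of these states has growing normal modes and is nonlinearly unstable: arbitrarily small smooth disturbances acquire a fixed amount of eddy kinetic energy in logarithmic time. We assume nothing about the Rossby number, the potential vorticity gradient or the separability of the flow.

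## 1 Introduction

Weather systems are usually studied as disturbances of a zonally symmetric flow, and their growth is attributed to baroclinic instability of that flow. McIntyre [17] proposed constructing the reference flow by an adiabatic rearrangement of the actual atmosphere. Methven and Berrisford [19] computed such Modified Lagrangian Mean (MLM) states from data, and Egan, Methven, Bourne and Cullen [8] proved that energy minimisation singles out one of them. A principal motivation in [8] is the question of whether the atmosphere is unstable. The minimisation there is over zonally symmetric rearrangements, so it leaves open the fate of disturbances that depend on longitude. That is the subject of this paper.

We first describe the results for a shallow atmosphere. Let $y$ be northward distance, $z$ height and $\phi$ latitude. Let $u$, $\Omega$ and $\Theta$ be the zonal wind, absolute angular velocity and potential temperature of a smooth background state, and put $f=2\Omega\sin\phi$. Suppose that at one point of the ground, away from the poles, the potential vorticity is non-zero and

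$$\partial_y\Omega=0,\qquad f\,\partial_zu\,\partial_y\Theta<0. \tag{1.1}$$

This is the normal situation where the mid-latitude surface westerlies have their greatest angular velocity.

We show that (1.1) forces exponential growth for the linearised equations (Theorem 4.2). Suppose in addition that the critical point is non-degenerate and the winds are subsonic. Then an open and dense set of these states has growing normal modes (Theorem 5.3) and is nonlinearly unstable in the energy norm (Theorem 6.2(i)). A weaker nonlinear instability holds for all of them (Theorem 6.2(ii)).

### 1.1 Motivation and physical problem statement

Let $V$ be the absolute velocity, $\theta$ the potential temperature and $\pi=c_p(\text{pressure}/p_r)^\kappa$ the Exner function. Put $\Gamma=\kappa/(1-\kappa)$. In a potential $\Phi$, the state $U=(V,\theta,\pi)$ of an ideal gas satisfies

$$
\begin{gathered}
\partial_tV+\nabla_VV+\theta\nabla\pi+\nabla\Phi=0,\qquad
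\partial_t\theta+V\cdot\nabla\theta=0,\\
\partial_t\pi+V\cdot\nabla\pi+\Gamma\pi\operatorname{div}V=0,
\end{gathered}\tag{1.2}
$$

with $V\cdot n=0$ on the boundary. In $\mathbb R^3$ these are the equations of a deep atmosphere.

Alternatively, pose (1.2) on the product $S_a^2\times\mathbb R$ of a sphere of radius $a$ and a line. Take $\Phi=gz+\frac12\Omega_E^2r^2$, where $r=a\cos\phi$ and $\Omega_E$ is the rotation rate of the planet. These are the non-hydrostatic shallow-atmosphere equations [27], written in the inertial frame. We call this the *shallow case*. Smooth energy-minimising MLM states are exact steady solutions in this case (Proposition 2.5).

For zonally symmetric disturbances there are finite-amplitude bounds on disturbance energy [1]. We ask whether any such bound survives in three dimensions.

### 1.2 Baroclinic instability in the atmospheric sciences

The classical theory of Charney [3], Eady [7], Charney and Stern [4] and Bretherton [2] is quasi-geostrophic. It provides special unstable profiles, necessary conditions for instability, and a growth mechanism based on the potential vorticity gradient at a critical layer.

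The mechanism used here is different, and is not new. In uniform vertical shear, a wave trapped at the ground can grow by coupling to inertia-gravity waves through an inertial level. This was found by numerical and asymptotic methods by Stone [26], Nakamura [21], Molemaker, McWilliams and Yavneh [20], and Plougonven, Muraki and Snyder [23]. The last paper treats a half-space problem and is the closest to ours. Lemma 3.4 proves that such a wave exists for all admissible parameter values, using a variant of the Miles–Howard identity [13].

In the mathematical literature, the local criteria of [10, 14] detect short-wave instabilities along particle paths, whereas our waves are created by the boundary. Barotropic zonal flows on the sphere are studied in [5]. Nonlinear instability is deduced from given spectral information in [11, 15, 16]. We know of no earlier proof of baroclinic instability for general zonal solutions of (1.2).

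Our quasimodes follow the construction of Hörmander and Davies; see [6]. Quasimodes of a non-self-adjoint operator need not be close to eigenvalues. That small perturbations can produce eigenvalues from them is known from work of Hager and Sjöstrand on random perturbations; see [25], which also exploits complex symmetry. Our perturbations must be real and must preserve the balance of the flow, and we find them by a variational argument. The nonlinear step uses Grenier's scheme [11].

### 1.3 Notation and conventions

The dot product is bilinear, and $(a\otimes b)\xi=(b\cdot\xi)a$. The real part of a matrix is its Hermitian part. We write $\mathbb C_+$ for the open upper half-plane. Constants $C$ and $c$ are positive and may change from line to line. We use the standard Fredholm and regularity theory of strongly elliptic conormal problems [18, Chapter 4].

### 1.4 Outline and main contributions

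Section 2 states the assumptions. Section 3 reduces the linearised problem to an equation for the pressure and analyses its short-wave limits. The main results are:

- Theorem 4.2, which proves exponential growth for the linearised equations;
- Theorem 5.3, which proves that growing normal modes exist generically;
- Theorem 6.2, which proves nonlinear instability.

## 2 Problem statement and assumptions

Let $\mathcal D$ be a compact, connected, rotationally symmetric domain with smooth boundary in $\mathbb R^3$ or in $S_a^2\times\mathbb R$. A spherical shell is the main example. Let $D$ be its meridional section, $\lambda$ longitude, $\mathbf K=\partial_\lambda$ and $r=|\mathbf K|$. The potential $\Phi$ is smooth and zonally symmetric.

A zonally symmetric state $\bar U=(\Omega\mathbf K,\Theta,\Pi)$ is a steady solution of (1.2) if and only if

$$\Theta\nabla\Pi-\Omega^2r\nabla r=-\nabla\Phi. \tag{2.1}$$

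Put $c_s^2=\Gamma\Theta\Pi$, and define on $D$

$$\mathbf f=-2\Omega\nabla r,\qquad \mathbf s=r\nabla\Omega,\qquad
\mathcal A=\mathbf f\otimes(\mathbf f-\mathbf s)-\nabla\Pi\otimes\nabla\Theta .$$

Taking the curl of (2.1) shows that $\mathcal A$ is symmetric.

**Definition 2.1 (Background state).** A *background state* is a smooth solution of (2.1) with $\Theta,\Pi>0$ such that $\mathcal A\ge0$ on $D$, and $\mathcal A\ge\mathbf f\otimes\mathbf f$ wherever $\mathbf s=0$.

The first inequality is symmetric stability. The second is static stability at points without shear.

**Assumption 2.2.** There is a boundary point $x_0$, off the axis, with meridional unit tangent $e_1$ and inner unit normal $e_2$, at which:

- A. $e_1\cdot\nabla\Omega=0$;
- B. $\mathcal A>0$;
- C. $\mathbf s\cdot\mathcal A^{-1}\mathbf f>0$ and $e_1\cdot\mathcal Ae_2\neq0$.

We write $\Omega_0=\Omega(x_0)$.

**Assumption 2.3.** Assumption 2.2 holds, the second derivative of $\Omega$ along the meridional boundary curve is non-zero at $x_0$, and $r|\Omega-\Omega_0|<c_s$ on $\mathcal D$.

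Where $\mathcal A>0$, the vectors $\mathbf f$ and $\nabla\Pi$ are independent. There we put $\mathbf t=\mathcal A^{-1}\mathbf f$, and define $\mathbf f^*$ by $\mathbf f^*\cdot\mathbf f=1$ and $\mathbf f^*\cdot\nabla\Pi=0$. Symmetry gives $\mathcal A\mathbf f^*=\mathbf f-\mathbf s$, so

$$\mathbf t-\mathbf f^*=\mathcal A^{-1}\mathbf s,\qquad \mathbf t\cdot(\mathbf f-\mathbf s)=1. \tag{2.2}$$

At $x_0$, in the basis $(e_1,e_2)$, write

$$\mathbf s=\Lambda e_2,\qquad \mathcal A=\begin{pmatrix}A&S\\S&A'\end{pmatrix},\qquad d=\det\mathcal A .$$

Reversing longitude changes the signs of $\mathbf f$ and $\mathbf s$ and preserves $\mathcal A$. We may therefore assume that $\Lambda>0$, and then $t_2>0$.

For a disturbance $W=(v,\vartheta,p)$, the linearisation of (1.2) is $\partial_tW=LW$. With $\bar V=\Omega\mathbf K$,

$$-LW=\begin{pmatrix}\nabla_{\bar V}v+\nabla_v\bar V+\vartheta\nabla\Pi+\Theta\nabla p\\
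\bar V\cdot\nabla\vartheta+v\cdot\nabla\Theta\\
\bar V\cdot\nabla p+v\cdot\nabla\Pi+\Gamma\Pi\operatorname{div}v\end{pmatrix}.$$

Call $W$ *admissible* if it is smooth and $v\cdot n=0$. It has *wavenumber* $k$ if $\mathcal L_{\mathbf K}W=ikW$. We use the energy norm

$$\|W\|^2=\int_{\mathcal D}\frac{|v|^2}{\Theta}+|\vartheta|^2+\frac{|p|^2}{\Gamma\Pi}.$$

For admissible $W$, integration by parts gives

$$\operatorname{Re}\langle LW,W\rangle\le C_L\|W\|^2. \tag{2.3}$$

A *growing mode* is a non-zero admissible $W$, of some wavenumber $k$, such that $(L+i\omega)W=0$ with $\omega\in\mathbb C_+$.

**Problem 2.4.** Given a background state, decide whether small disturbances grow in the energy norm.

We now relate this setting to that of [8].

**Proposition 2.5.** *Consider the shallow case.*

*(i) Suppose that an energy-minimising MLM state of [8] has positive surface pressure and is smooth up to the boundary. Then it is a background state on every domain $\mathcal D$ contained in the region that it occupies.*

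*(ii) At a point of the flat ground off the axis, Assumption 2.2 holds if and only if (1.1) holds and the potential vorticity is non-zero.*

*Proof.* (i) Let $\mathcal Z$ be the zonal angular momentum of the state. The cost in [8] is $\frac12(\mathcal Z/r-\Omega_Er)^2+\Theta\Pi$. Let $\psi$ be the Kantorovich potential and $\tau_\psi$ the constant of [8, Theorems 3.4 and 3.10], so that $\psi^c=\tau_\psi$ at the ground. Define height by $gz=\tau_\psi-\psi^c$. This is a smooth function of latitude and pressure, with negative derivative in pressure.

Optimality of the transport map says that, for each $x_1$, the function

$$x\mapsto \frac{\mathcal Z(x_1)^2}{2r(x)^2}+\Theta(x_1)\Pi(x)+\Phi(x)$$

is minimal at $x_1$. The first-order condition is (2.1), with $\Omega=\mathcal Z/r^2$. The Hessian at $x_1$ is $r^{-3}\nabla r\otimes\nabla\mathcal Z^2-\nabla\Pi\otimes\nabla\Theta=\mathcal A$. Hence $\mathcal A\ge0$.

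Where $\mathbf s=0$, the symmetric matrix $\mathcal A-\mathbf f\otimes\mathbf f$ is a multiple of $\nabla\Pi\otimes\nabla\Pi$. The multiple is non-negative, because $\mathbf f$ is horizontal and $\partial_z\Pi=-g/\Theta\ne0$.

(ii) Take $e_1$ to point north. Then $\mathbf f=fe_1$, and $\det\mathcal A$ is a positive multiple of $f$ times the potential vorticity. If A and B hold, then $\Lambda=\partial_zu$, $S=g\,\partial_y\Theta/\Theta$ and $\mathbf s\cdot\mathcal A^{-1}\mathbf f=-f\Lambda S/d$. ∎

**Remark 2.6.** On the whole shell, states satisfying Assumption 2.3 lie arbitrarily close to an isothermal atmosphere at rest relative to the planet. Take coordinates centred at a mid-latitude point of the ground. Add to $\Pi$ a cut-off version of $\varepsilon(yz+y^3)$, and solve (2.1) for $\Theta$ and $\Omega$.

## 3 Reduction to a pressure equation

### 3.1 The pressure equation

Fix $k\in\mathbb Z$ and $\omega\in\mathbb C_+$. Put $\sigma=\omega-k\Omega$ and $N=2+|k|+|\omega|$.

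**Lemma 3.1.** *Consider $(L+i\omega)W=F$ for admissible $W$ and smooth $F$, both of wavenumber $k$.*

*(i) Either there is a growing mode with parameters $(k,\omega)$, or there is a unique solution for every $F$.*

*(ii) Given $\gamma_1>0$ and $j$, there is $M_j$ such that $\|W\|_{H^j}\le N^{M_j}(\|W\|+\|F\|_{H^j})$ whenever $\operatorname{Im}\omega\ge\gamma_1$.*

*(iii) There is no growing mode with $k=0$.*

*(iv) A growing mode persists, with the same $k$ and a nearby $\omega$, for all background states sufficiently close in $C^1$.*

*Proof.* The first two equations form a pointwise linear system for $(v,\vartheta)$, with coefficients that are smooth on $\mathcal D$. Write $v=u\mathbf K/r+\mathbf v$ with $\mathbf v$ meridional. For $F=0$ the system reads

$$
\begin{gathered}
-i\sigma u+(\mathbf s-\mathbf f)\cdot\mathbf v=-ik\Theta p/r,\qquad
-i\sigma\mathbf v+u\mathbf f+\vartheta\nabla\Pi=-\Theta\nabla p,\\
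-i\sigma\vartheta+\mathbf v\cdot\nabla\Theta=0 .
\end{gathered}\tag{3.1}
$$

Its determinant is $\det(\mathcal A-\sigma^2)$, which has modulus at least $(\operatorname{Im}\omega)^4$. Hence $v=-\mathsf Q\nabla p+\mathsf Q'F$ for smooth tensors $\mathsf Q$ and $\mathsf Q'$. With $\varrho=\Pi^{1/\Gamma}$, the last equation becomes a conormal problem for the operator

$$p\mapsto-\operatorname{div}(\varrho\,\mathsf Q\nabla p)-\frac{i\sigma\varrho}{\Gamma\Pi}\,p. \tag{3.2}$$

The meridional block of $\mathsf Q$ is $i\sigma\Theta(\sigma^2-\mathcal A)^{-1}$. Its real part is positive, because for $\alpha\ge0$

$$\operatorname{Re}\frac{i\sigma}{\sigma^2-\alpha}=\frac{\operatorname{Im}\sigma}{2}\left(\frac1{|\sigma-\sqrt\alpha|^2}+\frac1{|\sigma+\sqrt\alpha|^2}\right). \tag{3.3}$$

This proves (iii).

On the axis, $\Theta\mathsf Q^{-1}=-i\sigma+2\Omega\nabla\mathbf K+i\mathcal A_0/\sigma$. Here $\nabla\mathbf K$ is skew, and $\mathcal A_0=-\nabla\Pi\otimes\nabla\Theta\ge0$. So the whole of $\mathsf Q$ has positive real part on and near the axis. It follows that $\varrho\mathsf Q+T\,\mathbf K\otimes\mathbf K$ has positive real part on all of $\mathcal D$ when $T$ is large.

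On functions of wavenumber $k$ we may add $-T(\partial_\lambda^2+k^2)$ to (3.2) without changing the equation or the boundary condition. The problem is then strongly elliptic, which gives (i).

If $\operatorname{Im}\omega\ge\gamma_1$, then $T$, the inverse ellipticity constant and each $C^j$ norm of the coefficients are bounded by powers of $N$. The elliptic estimates depend polynomially on these quantities, which gives (ii).

For (iv), the weak formulation is a holomorphic Fredholm family in $\omega$, and it is invertible for $\operatorname{Im}\omega>C_L$. Its singular points are therefore isolated. Suppose that arbitrarily close families had no singular point in a small disc about one of them. The maximum principle would bound their inverses uniformly at the centre, and the original family would be invertible there. ∎

The Fredholm property and the proof of (iv) also apply to states of class $C^4$.

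Now let $k\ne0$ and $F=0$, and regard $p$ as a function on $D$. Put $\mathbf v=-i\sigma\xi$ and $\mathsf D=\nabla+k\mathbf f/(r\sigma)$. Eliminating $u$ and $\vartheta$ gives

$$\xi=\Theta(\sigma^2-\mathcal A)^{-1}\mathsf Dp,\qquad
\frac{\operatorname{div}(\varrho\xi)}{\varrho}-\frac{k\,\mathbf f\cdot\xi}{r\sigma}=\left(\frac{k^2}{r^2\sigma^2}-\frac1{c_s^2}\right)\Theta p, \tag{3.4}$$

with $\xi\cdot n=0$. The weak formulation is given by the bilinear form

$$a(p,q)=\int_D\varrho\Theta\left[(\mathcal A-\sigma^2)^{-1}\mathsf Dp\cdot\mathsf Dq-\left(\frac{k^2}{r^2\sigma^2}-\frac1{c_s^2}\right)pq\right]r\,dA, \tag{3.5}$$

defined on functions with $pe^{ik\lambda}\in H^1(\mathcal D)$. Up to a constant factor, this is (3.2) tested against $qe^{-ik\lambda}/\sigma$. Hence $a$ is Fredholm of index zero. It is also *symmetric*, which will be essential in Section 5.

### 3.2 Local problems

Rescale (3.4) about a point by the length $r/k$, and let $k\to\infty$ with $\sigma$ bounded at that point. We obtain the *local problem*

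$$\xi=(\sigma^2-\mathcal A)^{-1}\mathsf Dp,\qquad
(\nabla-\mathbf f/\sigma)\cdot\xi=p/\sigma^2,\qquad \sigma=\mu-\mathbf s\cdot(Y,Z). \tag{3.6}$$

Here $\mathsf D=\nabla+\mathbf f/\sigma$, $\mu\in\mathbb C_+$, and $\mathcal A,\mathbf f,\mathbf s$ are frozen at the point. The problem is posed on the plane, or on the half-plane $Z>0$ with $\xi_2=0$ at $Z=0$. With $\mathsf M=(I-\mathcal A/\sigma^2)^{-1}$, it becomes

$$\operatorname{div}(\mathsf M\mathsf Dp)+\sigma^{-1}(2\mathbf s-\mathbf f)\cdot\mathsf M\mathsf Dp=p,\qquad (\mathsf M\mathsf Dp)_2\big|_{Z=0}=0. \tag{3.7}$$

On each set $\operatorname{Im}\sigma\ge\gamma_1>0$, this equation has two properties.

- (a) Its coefficients are bounded holomorphic functions of $\sigma$, and differ from those of $\Delta p=p$ by $O(1/|\sigma|)$.
- (b) By (a) and (3.3), $\operatorname{Re}[(1+iC/\sigma)\mathsf M]\ge c$ for large $C$. Local elliptic estimates therefore hold uniformly.

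Let $p$ be a bounded solution and $w$ an exponentially decaying Lipschitz weight. By (a), there is $R_0$ such that testing with $w^2\bar p$ gives

$$\int w^2(|\nabla p|^2+|p|^2)\le9\int|\nabla w|^2|p|^2\qquad\text{if }|\sigma|\ge R_0\text{ on }\operatorname{spt}w. \tag{3.8}$$

**Lemma 3.2.** *The local problem has no non-zero bounded solution (i) on the plane, or (ii) on the half-plane when $s_1\neq0$.*

*Proof.* First let $\mathbf s\neq0$. In case (i), rotate the plane so that $s_1\ne0$. Let $b_j$ be the supremum of the $H^1$ norms of $\partial_Y^jp$ over unit balls intersected with the domain. Differentiate the weak formulation $j$ times in $Y$. Apply Caccioppoli's inequality, using (b), and estimate the derivatives of the coefficients by (a) and Cauchy's inequality. This gives

$$b_j\le Cb_{j-1}+C\sum_{i=1}^j\binom ji C^i\,i!\,b_{j-i},\qquad\text{hence}\qquad b_j\le C^jj!\,b_0 .$$

So $p$ extends holomorphically in $Y$ to a strip. The function $p(Y-i\varepsilon/s_1,Z)$ is a bounded solution with $\mu$ replaced by $\mu+i\varepsilon$. The step $\varepsilon>0$ depends only on the frozen coefficients and on a lower bound for $\operatorname{Im}\mu$.

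After finitely many steps, $\operatorname{Im}\mu\ge R_0$. Then (3.8) with $w=e^{-|(Y,Z)|/4}$ shows that the continued solution vanishes. So does $p$.

Now let $\mathbf s=0$ in case (i). The coefficients are constant, so by Fourier transformation it suffices to exclude $p=e^{i\eta\cdot(Y,Z)}$ with $\eta$ real. Put $\xi_0=i(p/\sigma^2+\mathbf f\cdot\xi/\sigma)$ and $\mathcal A_0=\mathcal A-\mathbf f\otimes\mathbf f\ge0$. Then

$$\xi_0+\eta\cdot\xi=0,\qquad -\sigma^2\xi_0+i\sigma\,\mathbf f\cdot\xi=-ip,\qquad
(\mathcal A_0-\sigma^2)\xi-i\sigma\xi_0\mathbf f=-i\eta p .$$

Multiply the last two equations by $\bar\xi_0$ and $\bar\xi$ and add. We obtain

$$(|\xi_0|^2+|\xi|^2)\sigma^2+b\sigma-\bar\xi\cdot\mathcal A_0\xi=0$$

with $b$ real. This forces $\sigma$ to be real, a contradiction. ∎

### 3.3 Growing edge waves

We turn to the half-plane problem at $x_0$, where $\sigma=\mu-\Lambda Z$. Put $\tilde\xi=\xi+\mathbf tp/\sigma$. By (2.2), the singularities of (3.6) at $\sigma=0$ cancel:

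$$(\mathcal A-\sigma^2)\tilde\xi=-(\nabla+\sigma\mathbf t)p,\qquad(\nabla-\sigma\mathbf t)\cdot\tilde\xi=-|\mathbf t|^2p .$$

Seek solutions proportional to $e^{ilY}$ with $l$ real, and put $q=\tilde\xi_2$ and $E=A-\sigma^2$. Eliminating $\tilde\xi_1=-[Sq+(il+\sigma t_1)p]/E$ gives

$$\partial_Zp=\Big(\frac{ilS}E+\beta\Big)p-Gq,\qquad
\partial_Zq=\Big(\frac{ilS}E-\beta\Big)q-Bp, \tag{3.9}$$

where $\partial_Z=-\Lambda\partial_\sigma$ and

$$\beta=\sigma\Big(\frac{St_1}E-t_2\Big),\qquad G=A'-\sigma^2-\frac{S^2}E,\qquad B=t_2^2+\frac{l^2+At_1^2}E .$$

The boundary condition is $\sigma q=t_2p$ at $\sigma=\mu$.

By (a), the equation for $p$ has an irregular singularity of rank one at infinity. Its solutions behave like powers of $\sigma$ times $\exp(\pm\sqrt{1+l^2}\,\sigma/\Lambda)$ [22, Chapter 7]. Let $(p_l,q_l)(\sigma)$ be the solution that decays as $\operatorname{Re}\sigma\to-\infty$ in $\mathbb C_+$. It is unique up to a constant factor and can be chosen to depend smoothly on $l$. The only finite singularities of (3.9) are the inertial levels $\sigma=\pm\sqrt A$. So $(p_l,q_l)$ is holomorphic on $\mathbb C_+\cup\{|\sigma|<\sqrt A\}$.

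Let $\mathsf T(\mu,l):H^2(0,\infty)\to L^2(0,\infty)\times\mathbb C$ be the operator obtained from (3.7) by setting $\partial_Y=il$. By (b), after multiplication by $1+iC/\sigma$ its form is coercive, up to lower-order terms whose coefficients decay as $Z\to\infty$. Thus $\mathsf T(\mu,l)$ is Fredholm of index zero, and is invertible for large $|l|$. It is polynomial in $l$, so it is invertible for all but finitely many real $l$.

**Lemma 3.3.** *(i) $p_l(0)\ne0$ for every real $l$.*

*(ii) Every bounded solution of the half-plane problem at $x_0$ is a finite sum $\sum_jc_je^{il_jY}p_{l_j}(\mu-\Lambda Z)$, with distinct real $l_j$.*

*Proof.* (i) The pair $\big(\overline{p_l(-\bar\sigma)},-\overline{q_l(-\bar\sigma)}\big)$ also solves (3.9). If $p_l(0)=0$, it is proportional to $(p_l,q_l)$. Then $p_l$ decays at both ends of each horizontal line in $\mathbb C_+$, which contradicts Lemma 3.2(i).

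(ii) In (3.8) take $w=w_0(Z)e^{-|Y-Y_0|/8-\varepsilon Z}$, where the cut-off $w_0$ vanishes for small $Z$ and equals one for large $Z$. Let $\varepsilon\to0$. With elliptic regularity, this shows that $Y\mapsto p(Y,\cdot)$ is bounded in $H^2(0,\infty)$.

Its Fourier transform is supported in the finite set where $\mathsf T(\mu,\cdot)$ is not invertible. So $p$ is a finite sum of exponentials times polynomials in $Y$. The polynomials are constant because $p$ is bounded. ∎

**Lemma 3.4.** *For all large $l$, the function $\sigma q_l-t_2p_l$ has a simple zero $\hat\omega(l)\in\mathbb C_+$, and $l\hat\omega(l)\to t_2\sqrt d$ as $l\to\infty$. In particular, there is $l$ with $\operatorname{Im}\hat\omega(l)>0$ and $\operatorname{Im}\hat\omega'(l)\ne0$.*

*Proof.* Divide $(p_l,q_l)$ by $\exp(-ilS\Lambda^{-1}\int_0^\sigma E^{-1})$, whose modulus is bounded above and below for fixed $l$. This removes the terms $ilS/E$ from (3.9). Call the result $(p,q)$.

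*Step 1: a flux inequality.* Put $\psi=p/\sigma$, $\mathcal F=|\sigma|\operatorname{Im}(\psi\bar q)$ and $\nu=(A+|\sigma|^2)/|E|^2$. We have

$$\operatorname{Im}\frac\sigma E=\nu\operatorname{Im}\sigma,\qquad -\frac G\sigma=\sigma-\frac d{A\sigma}+\frac{S^2\sigma}{AE}.$$

Using these in (3.9) gives, on $\mathbb C_+$,

$$\frac{\partial_Z\mathcal F}{|\sigma|\operatorname{Im}\sigma}
=\frac{(d/A)|q|^2-\Lambda\operatorname{Re}(\psi\bar q)}{|\sigma|^2}+|q-t_2\psi|^2+\nu\left(\frac{|Sq+At_1\psi|^2}A+l^2|\psi|^2\right).$$

The first term is at least $-A\Lambda^2|\psi|^2/(4d|\sigma|^2)$, and $\nu\ge1/(A+|\sigma|^2)$. Recall that $S\neq0$. Hence there is $C_1$ such that, for large $l$ and $|\sigma|\ge C_1/l$,

$$\partial_Z\mathcal F\ge c_l\,|\sigma|\,\nu\,(|\psi|^2+|q|^2)\operatorname{Im}\sigma,\qquad c_l>0. \tag{3.10}$$

Since $\mathcal F\to0$ as $Z\to\infty$, we conclude that

$$\operatorname{Im}(p\bar q/\sigma)<0\qquad\text{for }\sigma\in\mathbb C_+\text{ with }\operatorname{Re}\sigma\le-C_1/l. \tag{3.11}$$

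*Step 2: the flux between the inertial levels.* At the regular singular point $-\sqrt A$, the exponents are $\pm ilS/(2\Lambda\sqrt A)$. They are distinct and purely imaginary, so $|p|^2+|q|^2$ is bounded below near this point in $\mathbb C_+$. Also, the integral of $\nu\operatorname{Im}\sigma$ along a short horizontal segment passing over $-\sqrt A$ has a positive limit as $\operatorname{Im}\sigma\downarrow0$.

Integrating (3.10) and passing to this limit gives $\mathcal F<0$ on the real interval $(-\sqrt A,-C_1/l)$. On $(-\sqrt A,\sqrt A)$ the system is real and trace-free, so $\operatorname{Im}(p\bar q)$ is constant. Therefore

$$\operatorname{Im}(p/q)>0\qquad\text{on }(-\sqrt A,\sqrt A). \tag{3.12}$$

*Step 3: the limit $l\to\infty$.* Put $x=l\sigma$ and $(P,Q)=(lp,q)$, normalised to have unit length at $x=0$. Locally uniformly in $x\in\mathbb C$, the system converges to

$$\Lambda P'=(d/A)Q,\qquad\Lambda Q'=P/A .$$

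This has the solutions $(\pm\sqrt d,1)\exp(\pm x\sqrt d/(A\Lambda))$.

By (3.11), every subsequential limit satisfies $\operatorname{Im}(P\bar Q/x)\le0$ far out on the ray $x\in(-1+i)\mathbb R_+$. If the solution with the lower sign were present, it would dominate on this ray and violate the inequality. Hence $g_l=P/Q\to\sqrt d$ locally uniformly on $\mathbb C$.

*Step 4: the root.* The boundary condition reads $x=t_2g_l(x)$. For large $l$, Rouché's theorem gives a unique simple root $x_l$ near $t_2\sqrt d$, and $x_l\to t_2\sqrt d$. Since $g_l'\to0$,

$$\operatorname{Im}x_l=t_2\operatorname{Im}g_l(\operatorname{Re}x_l)+o(1)\,|\operatorname{Im}x_l| .$$

By (3.12) and $t_2>0$, it follows that $\operatorname{Im}x_l>0$. Put $\hat\omega(l)=x_l/l$. Its imaginary part is smooth, positive and tends to zero, so it is not constant. ∎

## 4 Linear instability

Fix $l$ as in the last statement of Lemma 3.4. Write $\hat\omega=\hat\omega(l)$, $\hat\omega'=\hat\omega'(l)$ and $\gamma=\operatorname{Im}\hat\omega$.

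**Lemma 4.1 (Quasimodes).** *(i) Under Assumption 2.2, there are non-zero admissible $W_k$ of wavenumber $k$ such that*

$$\|(L+ik\Omega_0+i\hat\omega)W_k\|\le Ck^{-1/4}\|W_k\|\qquad\text{for large }k .$$

*(ii) Under Assumption 2.3, there is $b\in\mathbb R$ such that the following holds with $\omega_k=k\Omega_0+\hat\omega+b$. For every $M$ and all large $k$, there is an admissible $W_k$ of wavenumber $k$, with pressure $p_k\neq0$, such that*

$$(L+i\omega_k)W_k=(0,0,F_k),\qquad\|F_k\|_{H^M}\le k^{-M}\|p_k\|_{L^2}.$$

*Proof.* We first record some properties of $\mathsf T_0=\mathsf T(\hat\omega,l)$. Its kernel is spanned by $e(Z)=p_l(\hat\omega-\Lambda Z)$. Let the functional $e^*$ span its cokernel. For all $\mu$ and $l$,

$$\mathsf T(\mu,l)\,p_l(\mu-\Lambda\,\cdot)=\big(0,\;\mu(\mu q_l(\mu)-t_2p_l(\mu))\big).$$

The pair $(0,1)$ is not in the range of $\mathsf T_0$, since every decaying homogeneous solution is a multiple of $e$. Differentiating the identity and using the simplicity of the root, we obtain

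$$e^*(\partial_\mu\mathsf T\,e)\neq0,\qquad e^*(\partial_l\mathsf T\,e)=-\hat\omega'\,e^*(\partial_\mu\mathsf T\,e). \tag{4.1}$$

By (a) and polynomially weighted energy estimates, $\mathsf T_0$ has a continuous right inverse from Schwartz data annihilated by $e^*$ to Schwartz functions.

(ii) Let $(y,z)$ be boundary normal coordinates at $x_0$. Put $b=\frac12r\,\partial_y^2\Omega(x_0)\neq0$, and choose $y_1=\pm1$ so that $by_1\operatorname{Im}\hat\omega'>0$. Put $\ell=r(x_0)/k$ and $h=\ell^{1/4}$. We seek

$$p=e^{ily/\ell}\sum_{j\ge0}h^jp^{(j)}(\eta,Z),\qquad y=h^2y_1+h^3\eta,\qquad z=h^4Z .$$

Then $\ell\partial_y$ acts on the sum as $il+h\partial_\eta$, and

$$\sigma=\hat\omega-\Lambda Z-2hby_1\eta+O(h^2).$$

Multiply (3.4) by $\ell^2\sigma^2/\Theta$, and scale the boundary condition in the same way as in (3.7). Taylor expansion gives an operator $\sum_jh^j\mathsf T_j$, where

$$\mathsf T_1=-i\,\partial_l\mathsf T\,\partial_\eta-2by_1\eta\,\partial_\mu\mathsf T .$$

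The coefficients of each $\mathsf T_j$ and of the remainders grow at most polynomially in $(\eta,Z)$, together with their derivatives. By (4.1),

$$e^*\mathsf T_1(\varphi e)=e^*(\partial_\mu\mathsf T\,e)\,(i\hat\omega'\partial_\eta-2by_1\eta)\varphi(\eta).$$

By the choice of $y_1$, the operator on the right annihilates the decaying Gaussian $\varphi_0=\exp(by_1\eta^2/(i\hat\omega'))$. By variation of constants, it maps the Schwartz space onto itself.

Take $p^{(0)}=\varphi_0e$. The equation at order $h^j$ determines $p^{(j)}$ up to a term $\varphi_j(\eta)e$. We choose $\varphi_j$ to satisfy the solvability condition at order $h^{j+1}$. This produces Schwartz functions $p^{(j)}$ for all $j$.

Truncate the series at high order and multiply by a fixed cut-off near $x_0$. Remove the boundary residual by adding a term of the same order, of the form $Ze^{-Z}\varphi(\eta)$ times the phase and the cut-off. This is possible because $|\mathsf M_{22}|\ge c$, by (b). Defining $(v,\vartheta)$ by (3.1) proves (ii).

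(i) Use the same construction with $y_1=0$ and frequency $k\Omega_0+\hat\omega$. Keep only the term $\varphi_0e$, for any non-zero Schwartz function $\varphi_0$. Then $\|W\|\ge c\ell^{-1}\|p\|_{L^2}$. The residual $(0,0,F)$ has size $O(h\ell^{-2}\|p\|_{L^2})$, also with polynomial weights in $(\eta,Z)$.

Add $rF/(ik\Gamma\Pi)$ to the zonal velocity. This cancels $F$, preserves the boundary condition, and leaves a residual of size $O(h)\|W\|$ in the momentum equation. ∎

By (2.3), Lemma 3.1(i) and the Lumer–Phillips theorem, the closure of $L$ generates a semigroup $e^{tL}$ on $L^2$.

**Theorem 4.2.** *For every background state satisfying Assumption 2.2, there is $\gamma>0$ such that*

$$\|e^{tL}\|\ge e^{\gamma t}\qquad\text{for all }t\ge0 .$$

*In particular, there are finite-energy solutions of the linearised equations for which $e^{-\gamma t/2}\|W(t)\|$ is unbounded.*

*Proof.* Fix $t$. By Lemma 4.1(i) and Duhamel's formula,

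$$\|e^{tL}W_k-e^{-i(k\Omega_0+\hat\omega)t}W_k\|=o(1)\|W_k\|\qquad\text{as }k\to\infty .$$

This proves the inequality. The last statement follows from the uniform boundedness principle. ∎

## 5 Existence of growing normal modes

In this section Assumption 2.3 holds. The idea is to drive the smallest singular value of $a$ to zero by adjusting the background state. Lemma 4.1 shows that this value is already extremely small. Lemma 5.1 will show that it always responds to some balanced perturbation.

### 5.1 Balanced perturbations

Choose a relatively open neighbourhood $\mathcal O\subset D$ of $x_0$ whose closure avoids the axis, and on whose closure $\mathcal A>0$ and $\mathbf s\neq0$. We also require that $\overline{\mathcal O}$ meet the boundary in an arc along which the second derivative of $\Omega$ does not vanish. Fix $m\ge5$, and let $\mathcal X$ be the closure in $C^m$ of the real functions in $C_c^\infty(\mathcal O)$.

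For small $\chi\in\mathcal X$, replace $\Pi$ by $\Pi+\chi$. Since $\nabla\Pi$ and $\nabla r$ are independent on $\overline{\mathcal O}$, equation (2.1) determines new functions $\Theta$ and $\Omega^2$. We keep the sign of $\Omega$. The resulting state $\bar U_\chi$ agrees with $\bar U$ outside $\mathcal O$. It satisfies the inequalities of Definition 2.1, and Assumption 2.3 at a nearby point.

Linearising (2.1) in a direction $\chi'$ gives $\delta\Theta\,\nabla\Pi+r\,\delta\Omega\,\mathbf f=-\Theta\nabla\chi'$. Hence

$$r\,\delta\Omega=-\Theta\,\mathbf f^*\cdot\nabla\chi',\qquad\delta\mathcal A=\Theta\nabla^2\chi'+O(|\chi'|+|\nabla\chi'|). \tag{5.1}$$

In the local problem at $x_0$, these variations become $\delta\sigma=\mathbf f^*\cdot\nabla\zeta$ and $\delta\mathcal A=\nabla^2\zeta$, for a real function $\zeta(Y,Z)$. The corresponding variation of $\int(\mathcal A-\sigma^2)^{-1}\mathsf Dp\cdot\mathsf Dp-p^2/\sigma^2$ is

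$$\mathcal S_p(\zeta)=\int-\xi\cdot(\nabla^2\zeta)\xi+2\mathcal J\,\mathbf f^*\cdot\nabla\zeta,\qquad
\mathcal J=\sigma\,\xi\cdot\xi+\frac{p\,\mathbf f\cdot\xi}{\sigma^2}+\frac{p^2}{\sigma^3}.$$

**Lemma 5.1.** *Let $p$ be a non-zero bounded solution of the half-plane problem at $x_0$. Then $\operatorname{Re}\mathcal S_p(\zeta)\ne0$ for some real $\zeta\in C_c^\infty(\mathbb R\times(0,\infty))$.*

*Proof.* Suppose not. Then

$$\Sigma=\sum_{i,j}\partial_i\partial_j(\xi_i\xi_j)+2\,\mathbf f^*\cdot\nabla\mathcal J$$

is purely imaginary on the half-plane. By Lemma 3.3(ii), for each real $Y$ the functions $p$ and $\tilde\xi$ are holomorphic in $\sigma$ on $\mathbb C_+\cup\{|\sigma|<\sqrt A\}$. So $\Sigma$ is holomorphic on $\mathbb C_+$ and meromorphic at $0$. It is imaginary on a horizontal half-line at height $\operatorname{Im}\mu$, so the identity theorem gives

$$\Sigma(Y,\sigma)=-\overline{\Sigma(Y,\bar\sigma+2i\operatorname{Im}\mu)}\qquad\text{for }0<\operatorname{Im}\sigma<2\operatorname{Im}\mu .$$

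Thus $\Sigma$ has no pole at $\sigma=0$.

On the other hand, $\xi=-\mathbf tp/\sigma+O(1)$ near $\sigma=0$. By (2.2), $\mathcal J=-\Lambda t_2p^2/\sigma^3+O(\sigma^{-2})$. Since $\partial_Z=-\Lambda\partial_\sigma$,

$$\Sigma=6\Lambda^2t_2(t_2-f_2^*)\,\frac{p(Y,0)^2}{\sigma^4}+O(\sigma^{-3}),$$

where $p(Y,0)$ is the value at $\sigma=0$. By (2.2) again, $t_2-f_2^*=\Lambda A/d\ne0$.

Hence $\sum_jc_jp_{l_j}(0)e^{il_jY}=0$ for all $Y$. Lemma 3.3(i) then gives $c_j=0$ for all $j$, a contradiction. ∎

### 5.2 From quasimodes to eigenvalues

Let $a_\chi$ be the form (3.5) for the state $\bar U_\chi$, wavenumber $k$ and the frequency $\omega_k$ of Lemma 4.1(ii).

**Proposition 5.2.** *Suppose that, up to rotation, $x_0$ is the only critical point of $\Omega|_{\partial\mathcal D}$ with value $\Omega_0$. Then for every $j\geq 1$ and all large $k$ there is $\chi\in\mathcal X$, with $\|\chi\|_{C^m}\le k^{-j}$, for which $a_\chi$ has a non-trivial kernel.*

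*Proof.* Suppose that, along a sequence $k\to\infty$, the form $a_\chi$ is invertible on the whole closed ball $\|\chi\|_{C^m}\le k^{-j}$. Integrals and $L^2$ norms below are taken with respect to $r\,dA$.

*Step 1: an almost critical point.* Define $\mathsf R_\chi$ on $L^2$ by $a_\chi(\mathsf R_\chi F,q)=\int Fq$, and put $\varsigma(\chi)=1/\|\mathsf R_\chi\|$. This function is continuous and positive on the ball. By Lemma 4.1(ii), $\varsigma(0)\le\frac12k^{-j-m}$ for large $k$.

Ekeland's variational principle [9] gives $\chi_k$ such that $\varsigma(\chi_k)+k^{-m}\|\chi_k\|_{C^m}\le\varsigma(0)$ and

$$\varsigma(\chi)\ge\varsigma(\chi_k)-k^{-m}\|\chi-\chi_k\|_{C^m}\qquad\text{on the ball.} \tag{5.2}$$

In particular, $\chi_k$ lies in the interior of the ball. Write $\varsigma_k=\varsigma(\chi_k)$.

Since $a_{\chi_k}$ is symmetric, the compact real-linear map $F\mapsto\overline{\mathsf R_{\chi_k}F}$ is self-adjoint for $\operatorname{Re}\langle\cdot,\cdot\rangle$. Its eigenvalues change sign when the eigenvector is multiplied by $i$. So there is $p_k$ with $\|p_k\|_{L^2}=1$ and $\mathsf R_{\chi_k}\bar p_k=p_k/\varsigma_k$. That is,

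$$a_{\chi_k}(p_k,q)=\varsigma_k\int\bar p_kq\qquad\text{for all }q. \tag{5.3}$$

Let $\delta a[\chi']$ denote the derivative of $a_\chi$ at $\chi_k$ in the direction $\chi'$. For real $\tau\to0$,

$$\|\mathsf R_{\chi_k+\tau\chi'}\|\ge\operatorname{Re}\int\bar p_k\,\mathsf R_{\chi_k+\tau\chi'}\bar p_k
=\varsigma_k^{-1}-\tau\varsigma_k^{-2}\operatorname{Re}\delta a[\chi'](p_k,p_k)+o(\tau).$$

Comparing with (5.2) for both signs of $\tau$ gives

$$|\operatorname{Re}\delta a[\chi'](p_k,p_k)|\le k^{-m}\|\chi'\|_{C^m}. \tag{5.4}$$

*Step 2: blow-up.* By elliptic regularity, $p_ke^{ik\lambda}\in H^2(\mathcal D)$. So $p_k$ is continuous and vanishes on the axis. Let $|p_k|$ attain its maximum $m_k\ge c$ at $x_k$, and put $\ell_k=r(x_k)/k$. Pass to a subsequence with $x_k\to x_\infty$.

Rescale $p_k/m_k$ by the length $\ell_k$. If $x_k$ stays within $O(\ell_k)$ of the boundary, use boundary normal coordinates centred at the nearest boundary point. Otherwise, centre the coordinates at $x_k$.

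Multiply (5.3), in the form (3.4), by $\ell_k^2\sigma^2/\Theta$. The source term tends to zero, because $\ell_k\sigma$ is bounded. The estimates from (b) are uniform. Hence a subsequence converges, locally uniformly and in $H^1_{\rm loc}$, to a non-zero bounded function $p$ on the plane or the half-plane.

Suppose that $|\sigma(x_k)|\to\infty$. Then $p$ solves

$$\Delta p=\Big(1-\frac{r^2(\Omega-\Omega_0)^2}{c_s^2}(x_\infty)\Big)p,$$

with the Neumann condition in the case of a half-plane. The coefficient is positive by Assumption 2.3, so $p=0$. This is impossible.

Hence $\sigma(x_k)$ is bounded along a subsequence. It follows that $\Omega(x_\infty)=\Omega_0$ and that $p$ solves the local problem at $x_\infty$, with $\operatorname{Im}\mu=\gamma$. By Lemma 3.2, the domain is the half-plane and $s_1=0$. Thus $x_\infty$ is a critical point of $\Omega|_{\partial\mathcal D}$; boundary points on the axis are critical automatically. By hypothesis, $x_\infty=x_0$.

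*Step 3: contradiction.* Choose $\zeta$ for $p$ by Lemma 5.1. In the rescaled coordinates, put $\chi'=\ell_k^2\zeta(Y,Z)/\Theta(x_0)$. Then $\|\chi'\|_{C^m}\le Ck^{m-2}$. By (5.1) and the convergence in Step 2,

$$m_k^{-2}\,\delta a[\chi'](p_k,p_k)\longrightarrow(\varrho\Theta r)(x_0)\,\mathcal S_p(\zeta).$$

By (5.4), the real part of the left side is $O(k^{-2})$. This contradicts the choice of $\zeta$. ∎

**Theorem 5.3.** *Let $\mathcal B$ be the set of background states satisfying Assumption 2.3, with the $C^\infty$ topology. For every $k_0$, the states that have a growing mode of wavenumber $k\ge k_0$ form an open and dense subset of $\mathcal B$.*

*Proof.* Openness is Lemma 3.1(iv). For density, let $\bar U\in\mathcal B$, and choose $\chi'\in C_c^\infty(\mathcal O)$ with $\mathbf f^*\cdot\nabla\chi'(x_0)\neq0$.

For small $\tau$, the surface angular velocity of $\bar U_{\tau\chi'}$ has exactly one critical point in $\mathcal O$. By (5.1), its critical value has non-zero derivative in $\tau$. The critical values attained outside $\mathcal O$ do not depend on $\tau$, and they form a null set by Sard's theorem. So after an arbitrarily small smooth perturbation, the hypothesis of Proposition 5.2 holds.

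Apply that proposition with $k\ge k_0$ large, and approximate $\chi$ in $C^m$ by functions in $C_c^\infty(\mathcal O)$. By the proof of Lemma 3.1(iv), the resulting smooth states have growing modes of wavenumber $k$. They are arbitrarily close to $\bar U$ in $C^{m-1}$, and $m$ is arbitrary. ∎

## 6 Nonlinear instability

We use the following local existence theorem for the characteristic boundary problem [12]; see also [24]. A smooth solution of (1.2) with smooth forcing, given up to some time, extends uniquely as a smooth solution. The extension continues as long as its Lipschitz norm stays bounded and $\theta$ and $\pi$ stay bounded away from zero.

Put $[W]_j^2=\sum_{i\le j}\|\partial_t^iW\|_{H^{j-i}}^2$. The next lemma uses the usual scheme of estimates for this problem [24].

**Lemma 6.1.** *Let $m\ge3$. There are $\varepsilon_1,C_0>0$, depending only on $m$ and $\bar U$, with the following property. Let $U'$ be smooth on $[-1,T]\times\mathcal D$, satisfy the boundary condition, and solve (1.2) with residual $R$. Suppose that $[U'-\bar U]_{m+1}\le\varepsilon_1$ and*

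$$\mathcal I(t):=C_0\int_{-1}^te^{C_0(t-\tau)}[R(\tau)]_m^2\,d\tau<\varepsilon_1^2\qquad\text{on }[-1,T].$$

*Then (1.2) has a smooth solution $U$ on $[0,T]$ with $[U-U']_m^2\le\mathcal I$.*

*Proof.* Let $\kappa_0(t)$ be smooth, equal to $1$ for $t\le-\frac12$ and to $0$ for $t\ge0$. Solve (1.2) with forcing $\kappa_0R$ and with $U=U'$ for $t\le-\frac12$. Put $W=(v,\vartheta,p)=U-U'$, $\tilde R=(\kappa_0-1)R$ and $D_t=\partial_t+\nabla_V$. As long as $[W]_m\le\varepsilon_1$,

$$D_tv+\theta\nabla p=F_1,\qquad D_t\vartheta=F_2,\qquad D_tp+\Gamma\pi\operatorname{div}v=F_3, \tag{6.1}$$

with $[F]_j\le C([W]_j+[\tilde R]_j)$ for $j=m-1,m$. Define

$$\mathcal E^2=\sum_{i+j\le m}\|\partial_t^i\mathcal L_{\mathbf K}^jW\|_U^2+[\vartheta]_m^2+[\operatorname{curl}v]_{m-1}^2+[W]_{m-1}^2+[\tilde R]_{m-1}^2,$$

where $\|\cdot\|_U$ is the energy norm with $(\theta,\pi)$ in place of $(\Theta,\Pi)$.

The operators $\partial_t$ and $\mathcal L_{\mathbf K}$ preserve the boundary condition, so the first sum obeys the symmetric energy estimate. The quantities $\vartheta$ and $\operatorname{curl}v$ satisfy transport equations with velocity tangent to the boundary. Their sources are controlled, in the norms used, by $[W]_m+[\tilde R]_m$. The last two terms are differentiated directly. With the commutator estimates for $m\ge3$, we obtain

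$$\frac d{dt}\mathcal E^2\le C\big([W]_m^2+[R]_m^2\big).$$

It remains to show that $[W]_m\le C\mathcal E$. Let $n_j$ be the sum of the $H^j$ norms of $\partial_t^i\mathcal L_{\mathbf K}^{i'}(v,p)$ over $i+i'\le m-j$. Then $n_0\le C\mathcal E$.

Equations (6.1) express $\nabla p$ and $\operatorname{div}v$ through $(\partial_t+\Omega\mathcal L_{\mathbf K})(v,p)$, up to errors with $[\,\cdot\,]_{m-1}\le C(\mathcal E+\varepsilon_1[W]_m)$. The div–curl estimate for tangent vector fields therefore gives

$$n_j\le C(n_{j-1}+\mathcal E+\varepsilon_1[W]_m),\qquad1\le j\le m .$$

For small $\varepsilon_1$, induction on $j$ yields $[W]_m\le C\mathcal E$.

Gronwall's inequality now gives $[W]_m^2\le\mathcal I<\varepsilon_1^2$ for a suitable $C_0$. This bound controls the Lipschitz norm, so the solution continues up to time $T$. ∎

**Theorem 6.2.** *Let $\bar U$ be a background state and let $m\ge3$.*

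*(i) Suppose that $\bar U$ has a growing mode, as is the case on an open and dense subset of $\mathcal B$. Then there are $\varepsilon_0,C>0$ such that, for every small $\delta>0$, there is a smooth solution $U$ of (1.2) on an interval $[0,T]$, with $T\le C|\log\delta|$, satisfying*

$$\|U(0)-\bar U\|_{H^m}\le\delta,\qquad\|V(T)-V_{\rm z}\|_{L^2}\ge\varepsilon_0$$

*for every zonally symmetric vector field $V_{\rm z}$.*

*(ii) Suppose that $\bar U\in\mathcal B$. Then for every $\beta>0$ there are arbitrarily small $\delta$ and smooth solutions of (1.2) on $[0,T]$, with $T\le C|\log\delta|$, satisfying*

$$\|U(0)-\bar U\|_{H^m}\le\delta,\qquad\|U(T)-\bar U\|\ge\delta^\beta .$$

*Proof.* For $W=U-\bar U$, the system (1.2) has the form $\partial_tW=LW+\mathcal N(W,W)$, where $\mathcal N$ is bilinear and of first order. Let $W_{10}$ be admissible, of wavenumber $k$ and with $\|W_{10}\|=1$. Given $\omega\in\mathbb C_+$, put $W_{01}=\overline{W_{10}}$, $\alpha(t)=\alpha_0e^{-i\omega t}$ and

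$$U'=\bar U+\sum_{1\le a+b\le J}\alpha^a\bar\alpha^bW_{ab}.$$

For $a+b\ge2$, let $W_{ab}$ be the admissible solution, of wavenumber $(a-b)k$, of

$$\big(L+i(a\omega-b\bar\omega)\big)W_{ab}=-\sum\mathcal N(W_{a'b'},W_{a-a',b-b'}). \tag{6.2}$$

The frequency in (6.2) has imaginary part $(a+b)\operatorname{Im}\omega$. When these equations are uniquely solvable, $U'$ is real.

(i) By (2.3), the growth rates of growing modes have a finite supremum. Choose a growing mode $W_{10}$ whose growth rate exceeds half of this supremum. By Lemma 3.1, $k\neq0$ and (6.2) is uniquely solvable. The velocity $v_{10}$ is non-zero, since otherwise the equations would give $\vartheta_{10}=p_{10}=0$.

Fix $J\geq 2$ with $2(J+1)\operatorname{Im}\omega>C_0$. While $|\alpha|\le1$, we have $[R]_m\le C|\alpha|^{J+1}$, and hence $\mathcal I\le C|\alpha|^{2J+2}$. Lemma 6.1 therefore applies until the time $T$ at which $|\alpha(T)|=\varepsilon$, where $\varepsilon$ is small and independent of $\alpha_0$.

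Take $|\alpha_0|=c\delta$. The initial disturbance is then at most $\delta$ in $H^m$, and $T\le C|\log\delta|$. The component of $V(T)$ of wavenumber $k$ is $\alpha(T)v_{10}+O(\varepsilon^2)$. This proves (i).

(ii) Call $\gamma'>0$ *attained* if, for every $M$, there are $k$, $\omega$ and an admissible $W$ of wavenumber $k$ such that

$$\operatorname{Im}\omega\ge\gamma',\qquad\|W\|=1,\qquad\|(L+i\omega)W\|_{H^M}\le N^{-M}, \tag{6.3}$$

where $N=2+|k|+|\omega|$. By Lemma 4.1(ii) and (2.3), the supremum $\gamma_*$ of the attained values is positive and finite.

The value $\frac43\gamma_*$ is not attained. So there is $M_0$ such that $\|W\|\le N^{M_0}\|(L+i\omega)W\|_{H^{M_0}}$ for all admissible $W$ of wavenumber $k$, whenever $\operatorname{Im}\omega\ge\frac43\gamma_*$. By Lemma 3.1, the equation $(L+i\omega)W=F$ is uniquely solvable in this range. The solution loses at most $M_0$ derivatives, with bounds polynomial in $N$.

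Fix $J\ge2$ with $\frac43(J+1)\gamma_*>C_0+1$. Take $(k,\omega,W_{10})$ satisfying (6.3) with $\gamma'=\frac23\gamma_*$ and $M$ large. By Lemma 3.1(ii) and (6.2), there is $M_1$, independent of $M$, such that for $|\alpha|\le1$

$$[U'-\bar U]_{m+1}\le N^{M_1}|\alpha|,\qquad\|U'-\bar U-2\operatorname{Re}(\alpha W_{10})\|\le N^{M_1}|\alpha|^2,$$

$$[R]_m\le N^{M_1}\big(|\alpha|^{J+1}+N^{-M}|\alpha|\big).$$

Let $|\alpha|$ run from $N^{-H}$ at $t=0$ to $N^{-M_2}$ at $t=T$, where $H>M_2$. Then $T\le CH\log N$, and

$$\mathcal I^{1/2}\le CN^{M_1}\big(|\alpha|^{J+1}+N^{CH-M}|\alpha|\big).$$

Fix $M_2$ large in terms of $M_1$ and the constants. Given $H$, take $M\ge CH+M_2$. Since $N\ge2$, Lemma 6.1 then applies and gives

$$[U-U']_m\le|\alpha|,\qquad\|U-\bar U-2\operatorname{Re}(\alpha W_{10})\|\le\tfrac12|\alpha| .$$

Choose the phase of $\alpha_0$ so that $\|2\operatorname{Re}(\alpha(T)W_{10})\|\ge|\alpha(T)|$. The initial disturbance is at most $\delta=2N^{M_1-H}$ in $H^m$. The final disturbance is at least $\frac12N^{-M_2}$ in the energy norm. Taking $H$ large proves (ii). ∎

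## 7 Conclusion

Minimising energy among zonally symmetric rearrangements does not give stability in three dimensions. For every smooth state with non-zero potential vorticity at a point where (1.1) holds, the linearised Euler equations have exponentially growing solutions. Under Assumption 2.3, no estimate of the form $\|U(t)-\bar U\|\le C\|U(0)-\bar U\|_{H^m}^\beta$ can hold for all times, whatever $m$ and $\beta>0$ are. Generically, there are growing normal modes and the state is Lyapunov unstable.

The results have three limitations.

1. Normal modes and Lyapunov instability are proved for an open and dense subset of $\mathcal B$. We do not know whether every state in $\mathcal B$ has a growing mode.
2. The waves that we construct are short. Asymptotic calculations [23] indicate that their growth rate is exponentially small in the Rossby number, so they should not be identified with the fastest-growing synoptic waves.
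3. We assume that the background state is smooth, and we evolve disturbances by the non-hydrostatic equations with rigid boundaries. States with fronts, and disturbances governed by the hydrostatic primitive equations, are not covered.
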